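# Quantitative unique continuation for waves with coefficients analytic on short time intervals. Application to the cost of approximate controls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the stability estimate of Laurent and Léautaud for the wave equation to lower order terms that are not analytic during most of the observation. On a closed or strictly convex manifold, analyticity on one time interval of arbitrarily small length $2\ell$ gives unique continuation from any open set in the optimal time. On any compact manifold with boundary, finitely many such intervals suffice.

The cost $e^{\kappa\mu}$ becomes a tower of $N=O(1/\ell)$ exponentials for bounded potentials. On closed manifolds it becomes $\exp(\kappa\mu^{s^{N-1}})$ for potentials of Gevrey class $s$. On flat tori we compute $N$ and prove that the height and the exponent are optimal.

We also show that Tataru's local theorem for waves only needs analyticity on a dense open set of times.

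## 1. Introduction and main results

We study how much analyticity in time is needed to recover a wave from a local observation. Let $(M,g)$ be a smooth compact connected Riemannian manifold, with or without boundary. Set $Q=(-T,T)\times M$, $\Box=\partial_t^2-\Delta_g$ and
$$P=\Box+W_0\partial_t+W_1\cdot\nabla+V .$$
For $(u_0,u_1)\in H^1_0\times L^2$ and $f\in L^2(Q)$, let $u$ solve
$$Pu=f,\qquad u|_{\partial M}=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).$$

The observation $\operatorname{obs}(u)$ is either $\|u\|_{L^2((-T,T)\times\omega)}$ or $\|\partial_\nu u\|_{L^2((-T,T)\times\Gamma)}$, where $\omega\subset M$ or $\Gamma\subset\partial M$ is a nonempty open set. Let $\mathcal L$ be the largest distance from a point of $M$ to this set. We say that *the cost is $F$* if, for all data and all $\mu\ge2$,
$$\|(u_0,u_1)\|_{L^2\times H^{-1}}\le F(\mu)\big(\operatorname{obs}(u)+\|f\|_{L^2}\big)+\frac1\mu\|(u_0,u_1)\|_{H^1\times L^2}.\tag{1.1}$$
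This implies unique continuation. By the duality argument of [R95], it also bounds the cost of approximate controls with precision $\varepsilon$ by $CF(C/\varepsilon)$.

After work of Robbiano [R91], Tataru [T95] proved unique continuation for $T>\mathcal L$, which is the optimal time. His theorem and its extensions [RZ, H97, T99] require the coefficients to be analytic in $t$. Under this assumption, Laurent and Léautaud [LL, Theorems 1.1 and 6.1] obtained the cost $e^{\kappa\mu}$, which is optimal by a result of Lebeau [Leb]. An almost optimal estimate was found independently in [BKL]. The observation norm was weakened in [LL22], and the blow-up of the constants near the maximal domain is studied in [FO].

Without analyticity, local uniqueness fails for smooth potentials [AB] and even for Gevrey potentials [H00]. The geometric control condition of [BLR] does not restore it [LLZ]. The positive results rely on Hörmander's pseudoconvexity [H85] or on curvature conditions [AFO], which restrict the geometry.

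We show that analyticity can be dropped outside a set of times of arbitrarily small measure, with no loss in the observation time. We then determine how the cost changes.

### 1.1. The wave equation

Throughout, $T>\mathcal L$, and the coefficients are complex valued with
$$V,\ W_0,\ W_1,\ \partial_tW_0,\ \partial_tW_1,\ \operatorname{div}W_1\in L^\infty(Q).\tag{1.2}$$
A *window* is an open interval of $(-T,T)$ on which $t\mapsto(V,W_0,W_1)(t,\cdot)$ is real analytic with values in $L^\infty(M)$. Define $E_0(\mu)=\mu$ and $E_{k+1}=\exp E_k$.

**Theorem 1.1 (One window).** *Assume that $\partial M$ is empty or strictly convex, and let $|t_0|<T-\mathcal L$. There is $C$, depending only on $(M,g)$, the observation set, $T$ and $t_0$, with the following property. If $(t_0-\ell,t_0+\ell)$ is a window, the cost is $E_N(\kappa\mu)$ for some $\kappa>0$ and some $N\le C/\ell$. If $\ell>\mathcal L$, one can take $N=1$, for any $M$.*

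The last assertion is the estimate of [LL]. For general boundaries we use several windows.

**Theorem 1.2 (Finitely many windows).** *For any $M$, there are $\delta,C>0$, depending only on $(M,g)$, the observation set and $T$, with the following property. If every subinterval of $(-T,T)$ of length $\delta$ contains the midpoint of a window of length $2\ell$, the cost is $E_N(\kappa\mu)$ for some $\kappa>0$ and some $N\le C/\ell$.*

This covers all coefficients satisfying (1.2) that are analytic on a dense open set of times. For Gevrey potentials the tower collapses to one exponential, so the stability remains logarithmic.

**Theorem 1.3 (Gevrey potentials).** *In Theorem 1.1, assume also that $\partial M=\emptyset$, $W_0=W_1=0$, and $V$ is smooth with $\|\partial_t^jV\|_{L^\infty}\le A^{j+1}j!^s$ for some $A>0$, $s>1$ and all $j$. Then the cost is $\exp(\kappa\mu^{s^{N-1}})$, with the same $N$.*

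Under geometric control there is no loss at all. By [LLZ], the following corollary fails without a window.

**Corollary 1.4.** *In Theorem 1.1 or 1.2, let $W_0=W_1=0$ and $f=0$. If*
$$\|(u_0,u_1)\|_{H^1\times L^2}\le C\|u\|_{H^1((-T,T)\times\omega)}$$
*holds for $\Box$, then it holds for $P$, with another constant.*

### 1.2. Optimality

One might hope to keep the cost $e^{\kappa\mu}$ with a short window. This is false, and every exponential in the tower is needed.

Let $M=(\mathbb R/2D\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$ be a flat torus, with coordinates $(x,y)$, $|x|\le D$. Let $\omega=\{|x|>\mathcal L\}$, with $0<\mathcal L<D$.

**Theorem 1.5.** *In this geometry, let $0<\ell<T$ and let the integer $N\ge1$ satisfy*
$$(1-\ell/T)^N<1-\mathcal L/T<(1-\ell/T)^{N-1}.\tag{1.3}$$

*(a) If $(-\ell,\ell)$ is a window, Theorems 1.1 and 1.3 hold with this $N$.*

*(b) For every $m\ge1$ there are $c>0$ and $V\in C^m$, vanishing for $|t|\le\ell$, such that (1.1) for $\Box+V$ with $F(\mu)=E_N(c\mu)$ fails for arbitrarily large $\mu$.*

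*(c) For every $s>1$ there is $V$ of Gevrey class $s$, vanishing for $|t|\le\ell$, such that for every $a<s^{N-1}$, (1.1) for $\Box+V$ with $F(\mu)=\exp(\mu^a)$ fails for arbitrarily large $\mu$.*

Thus $N\sim\frac T\ell\log\frac T{T-\mathcal L}$ as $\ell\to0$, and the single exponential is lost as soon as $\ell<\mathcal L$. The potentials in (b) and (c) are complex valued. We prove lower bounds only in this geometry, and we do not know whether one window suffices when $\partial M$ is not convex.

### 1.3. Local uniqueness for time dependent metrics

**Theorem 1.6.** *Let $P=\partial_t^2-\sum g^{jk}(t,x)\partial_j\partial_k+R$ on an open subset of $\mathbb R^{1+n}$, with $(g^{jk})$ real and positive definite, $R$ of order one, and all coefficients smooth. Assume that the coefficients are analytic in $t$ on $\{t\in\mathcal A\}$, where $\mathcal A\subset\mathbb R$ is open and dense. Then $H^1_{\rm loc}$ solutions of $Pu=0$ have local unique continuation across every smooth noncharacteristic hypersurface.*

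Density is necessary when $n\ge2$. Indeed, the counterexample of [AB] can be placed in any time interval disjoint from $\mathcal A$.

### 1.4. Idea of the proof

Tataru's theorem is usually applied along timelike hypersurfaces sweeping out a double cone. Away from the time slice through the tip, these hypersurfaces can be taken almost characteristic. Their tangent null geodesics are then almost radial and hardly feel the curvature of the spheres. A slight bending in time therefore makes them strongly pseudoconvex, and analyticity is needed only to pass the tip. Pseudoconvex hypersurfaces close to characteristic ones were used in [IK, Ler], near the intersection of two characteristic hypersurfaces.

We alternate between Hörmander's estimate outside the window and the estimate of [LL] inside it. Each round moves the tip by a distance of order $\ell$ and costs one exponential.

For the lower bounds, a beam leaks an exponentially small tail while it crosses the window. A potential then absorbs this tail into a second beam of much higher frequency, and so on. This is a finite version of the cascades in [AB, H00, GS].

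## 2. Preliminaries

### 2.1. Notation

Until Section 5 the observation is internal, and we only use $V,W_j,\partial_tW_j\in L^\infty$. Neighborhoods are relative to $Q$ or $M$. We fix a closed Riemannian manifold $\hat M$ containing $M$. Let $p$ be the principal symbol of $\Box$ and $H_p$ its Hamiltonian field.

Let $\mathcal H$ be the space of $u\in H^1(Q)$ with Dirichlet condition and $Pu\in L^2_tH^{-1}_x$. Put
$$\|u\|_1=\|u\|_{H^1(Q)},\qquad \mathcal O(u)=\|u\|_{L^2((-T,T)\times\omega)}+\|Pu\|_{L^2_tH^{-1}_x}.$$

### 2.2. The Carleman estimate

A smooth real function $\psi$ is *admissible* at $z\in Q$ if:

- $\psi(z)=0$ and $p(z,d\psi(z))\ne0$;
- $H_p^2\psi(z,\zeta)>0$ whenever $\zeta\neq0$ and $p(z,\zeta)=H_p\psi(z,\zeta)=0$;
- $\partial_\nu\psi(z)<0$ if $z$ lies on the lateral boundary, $\nu$ being the outward normal.

We use the following classical fact. See [H85, §§28.2–28.3] in the interior, and [LL, Lemma 3.4 and Proposition 5.10] with no analytic variable at the boundary. If $\psi$ is admissible at $z$, there are an arbitrarily small neighborhood $B$ of $z$ and a smooth $\varphi$ with $\varphi(z)=0$ and $\varphi<0$ on $(\overline B\cap\{\psi\le0\})\setminus\{z\}$, such that
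$$\tau\|e^{\tau\varphi}\nabla_{t,x}v\|_{L^2}^2+\tau^3\|e^{\tau\varphi}v\|_{L^2}^2\le C\|e^{\tau\varphi}\Box v\|_{L^2}^2 .$$
This holds for large $\tau$ and all $v\in H^2$ supported in $B$ with Dirichlet condition.

**Lemma 2.1.** *There are open sets $U\ni z$ and $U'\Subset B\cap\{\psi>0\}$ with the following property. For every $A$ there are $C,\kappa$, independent of $J$, such that every $v\in H^2(B;\mathbb C^J)$ with Dirichlet condition and $|\Box v|\le A(|v|+|\nabla_{t,x}v|)+|G|$ satisfies*
$$\|v\|_{H^1(U)}\le C\mu^\kappa\big(\|v\|_{H^1(U')}+\|G\|_{L^2(B)}\big)+C\mu^{-1}\|v\|_{H^1(B)},\qquad\mu\ge1.$$

*Proof.* Take $\chi\in C_c^\infty(B)$ equal to $1$ near $z$. For some $c>0$, the set $\operatorname{supp}\nabla\chi\cap\{\varphi\ge-2c\}$ is compact in $B\cap\{\psi>0\}$. Let $U'$ be a small neighborhood of it, and choose $U$ so that $\chi=1$ and $\varphi>-c$ on $U$.

Apply the Carleman estimate to each component of $\chi v$, sum, and absorb the lower order terms. For large $\tau$ this bounds $\|v\|_{H^1(U)}$ by
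$$Ce^{C\tau}(\|v\|_{H^1(U')}+\|G\|_{L^2})+Ce^{-c\tau}\|v\|_{H^1(B)}.$$
Take $\mu=e^{c\tau}$. Bounded values of $\mu$ are trivial. ∎

### 2.3. The estimates inside a window

Write $\vartheta_\mu=e^{-D_t^2/\mu}\vartheta$. Let $m_\mu$ be the same regularization of a fixed cutoff $m\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-3/4,3/4]$.

**Theorem 2.2 (Laurent–Léautaud).** *Let $I=(t_0-\ell,t_0+\ell)$ be relatively compact in a window. Let $\operatorname{dist}(x_0,x_1)<\ell$, and let $B_0$ be an open neighborhood of $x_0$.*

*(a) There are a neighborhood $U$ of $(t_0,x_1)$ and $C,\kappa\ge1$ such that, for $\mu\ge1$ and $v\in H^2(I\times M)$ with Dirichlet condition,*
$$\|v\|_{L^2(U)}\le Ce^{\kappa\mu}\big(\|v\|_{H^1(I\times B_0)}+\|Pv\|_{L^2(I\times M)}\big)+C\mu^{-1}\|v\|_{H^1(I\times M)}.$$

*(b) Assume that $\partial M=\emptyset$ and that the coefficients are smooth. There are $\vartheta\in C_c^\infty(I\times B_0)$ and $\tilde\vartheta\in C_c^\infty(I\times M)$, with $\tilde\vartheta=1$ near $(t_0,x_1)$, such that for every $\kappa>0$ there are $C,c,\beta>0$ with*
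$$\|m_\mu(\tfrac{D_t}{\beta\mu})\tilde\vartheta_\mu v\|_{H^1}\le Ce^{\kappa\mu}\big(\|m_\mu(\tfrac{D_t}{\mu})\vartheta_\mu v\|_{H^1}+\|Pv\|_{L^2(I\times M)}\big)+Ce^{-c\mu}\|v\|_{H^1}$$
*for all large $\mu$ and all $v\in H^1(\mathbb R\times M)$ with $Pv\in L^2(I\times M)$.*

Part (a) is [LL, Theorem 6.3] in the pointwise form established in its proof, before $M$ is covered by compactness. Part (b) is [LL, Theorem 4.7 and Definition 4.1], applied to the foliation constructed in that proof.

### 2.4. Regularization in time

The estimates above take $H^1$ norms as input, whereas Theorem 2.2(a) returns an $L^2$ norm. The next lemma bridges this gap. A subscript $h$ denotes convolution in $t$ with a standard mollifier at scale $h$.

**Lemma 2.3.** *Let $Q'=(-T',T')\times M$ with $T'<T$, and let $U'\Subset U''\subset Q'$ be open. For $u\in\mathcal H$ and small $h$, put $\varepsilon_h=h\|u\|_1+h^{-2}\mathcal O(u)$. There is $v\in H^2(Q')$ with Dirichlet condition such that*
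$$\|u-v\|_{L^2(Q')}+\|(P-V+V_h)v\|_{L^2(Q')}\le C\varepsilon_h,$$
$$\|v\|_{H^1(Q')}\le C(\|u\|_1+\varepsilon_h),\qquad \|v\|_{H^1(U')}\le C\big(\varepsilon_h+h^{-2}\|u\|_{L^2(U'')}\big).$$

*Proof.* Let $f=Pu$ and $\tilde P=P-V+V_h$. Since $W_0,W_1$ are Lipschitz in $t$, their commutators with the mollifier are $O(h)$ on $L^2$. Also $V_hu_h-(Vu)_h$ is an average of the functions $V(t-t')(u_h(t)-u(t-t'))$ with $|t'|\le h$. Hence $\tilde Pu_h=f_h+r$ with $\|r\|_{L^2}\le Ch\|u\|_1$.

Let $w=(1-\Delta_g)^{-1}f_h$, with Dirichlet condition. Then $\|\partial_t^jw\|_{L^2_tH^1_x}\le Ch^{-j}\mathcal O(u)$ for $j\le2$. The function $v=u_h-w$ satisfies
$$\tilde Pv=r-(\partial_t^2-1+W_0\partial_t+W_1\cdot\nabla+V_h)w.$$
This gives all the bounds except the last.

The equation and elliptic regularity give $\|v\|_{H^2(Q')}\le Ch^{-2}\varepsilon_h$. For $U'\Subset\tilde U\Subset U''$, interpolation gives
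$$\|v\|_{H^1(U')}\le Ch^2\|v\|_{H^2(Q')}+Ch^{-2}\|v\|_{L^2(\tilde U)}.$$
Finally, $\|v\|_{L^2(\tilde U)}\le\|u\|_{L^2(U'')}+C\mathcal O(u)$. ∎

## 3. The local estimates

For each class of coefficients we construct open sets $Z_0\subset Z_1\subset\cdots\subset Q$, and open subsets $Z_k^*\subset Z_k$ for $k\ge1$, with three properties.

- **(Z0)** $(-T,T)\times\omega\subset Z_0$.
- **(Z1)** If $\psi$ is admissible at $z$ and $Z_k$ contains $\{\psi>0\}$ near $z$, then $z\in Z_k$.
- **(Z2)** If $I=(t_0-\ell,t_0+\ell)$ is a window, $I\times\{x_0\}\subset Z_k$ and $\operatorname{dist}(x_0,x_1)<\ell$, then $(t_0,x_1)\in Z^*_{k+1}$.

When checking (Z2), we may decrease $\ell$ slightly. We may thus assume that $\overline I$ lies in a window and that $\overline I\times\overline B_0\subset Z_k$ for a neighborhood $B_0$ of $x_0$.

### 3.1. Bounded coefficients

We say that $U\subset Q$ *has cost $F$* if
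$$\|u\|_{L^2(U)}\le F(\mu)\mathcal O(u)+\mu^{-1}\|u\|_1\qquad(u\in\mathcal H,\ \mu\ge2).\tag{3.1}$$
Let $Z_k$ be the set of points having a neighborhood of cost $E_k(\mu^\kappa)$ for some $\kappa$. Define $Z_k^*$ in the same way with $E_k(\kappa\mu)$. Then $Z_k^*\subset Z_k\subset Z_{k+1}^*$.

Constants in front of either term of (3.1) are absorbed by replacing $\mu$ with $C\mu$ and increasing $\kappa$. In particular, every compact subset of $Z_k$ or $Z_k^*$ has a neighborhood with a cost of the corresponding form.

**Proposition 3.1.** *These sets satisfy (Z0)–(Z2).*

*Proof.* Property (Z0) is clear.

For (Z1), take $U,U'$ from Lemma 2.1, with $U'\Subset U''\Subset Z_k$. Apply that lemma to the function $v$ of Lemma 2.3, with $h$ a small constant times $\mu^{-\kappa-1}$. This gives
$$\|u\|_{L^2(U)}\le C\mu^{3\kappa+2}\big(\|u\|_{L^2(U'')}+\mathcal O(u)\big)+C\mu^{-1}\|u\|_1 .$$
Insert (3.1) for $U''$, with parameter $\mu^{3\kappa+3}$. We obtain a cost $E_k(\mu^{\kappa'})$ for $U$.

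For (Z2), take $U'=I\times B_0\Subset U''\Subset Z_k$. On $I\times M$ we have $|V-V_h|\le Ch$, so $\|Pv\|_{L^2(I\times M)}\le C\varepsilon_h$. Apply Theorem 2.2(a) to $v$, with $h$ a small constant times $e^{-2\kappa\mu}$:
$$\|u\|_{L^2(U)}\le Ce^{5\kappa\mu}\big(\|u\|_{L^2(U'')}+\mathcal O(u)\big)+C\mu^{-1}\|u\|_1 .$$
Insert (3.1) for $U''$, with parameter $e^{6\kappa\mu}$. Since $E_k(e^{\kappa'\mu})=E_{k+1}(\kappa'\mu)$, the result follows. ∎

### 3.2. Gevrey coefficients

We now assume the hypotheses of Theorem 1.3. In this subsection $Pu\in L^2(Q)$, and $\mathcal O(u)$ contains the $L^2$ norm of $Pu$.

Let $\Pi_\Lambda=\mathbf 1_{|D_t|\le\Lambda}$. Let $\mathcal G$ be the algebra generated by the products $\chi^0(t)\chi^1(x)$, with $\chi^0\in C_c^\infty((-T,T))$ of Gevrey class $s$ and $\chi^1$ smooth. For $\chi\in\mathcal G$, the decay of the Fourier transform in time gives
$$\|\Pi_{J^s}\,\chi\,(1-\Pi_{2J^s})\|_{H^1\to H^1}\le Ce^{-cJ}.\tag{3.2}$$

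Call $\chi\in\mathcal G$ *$k$-good* if, for some $C,c>0$, all $u$ and all $J\ge1$,
$$\|\Pi_{J^s}\chi u\|_{H^1}\le\exp(CJ^{s^k})\,\mathcal O(u)+Ce^{-cJ}\|u\|_1.\tag{3.3}$$
It suffices to check this for large integers $J$. By (3.2), the $k$-good functions form an ideal of $\mathcal G$.

Let $Z_k$ be the set of points near which some $k$-good function equals $1$. Every $\chi\in\mathcal G$ supported in $Z_k$ is $k$-good, because $\chi=\chi(1-\prod(1-\chi_i))$ for finitely many $k$-good $\chi_i$. Let $Z_k^*$ consist of the points of $Z_k$ having a neighborhood of cost $\exp(\kappa\mu^{s^{k-1}})$ for some $\kappa$.

**Proposition 3.2.** *These sets satisfy (Z0)–(Z2).*

*Proof of (Z0).* Let $\chi$ be supported in $(-T,T)\times\omega$. Then $\|\Pi_\Lambda\chi u\|_{L^2}\le C\mathcal O(u)$. The equation gives $\|\Pi_\Lambda\chi u\|_{H^2}\le C\Lambda(\|u\|_1+\mathcal O(u))$. Interpolation yields (3.3) with $k=0$.

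*Proof of (Z1).* Take $U,U'$ from Lemma 2.1. Choose a $k$-good $\chi$ equal to $1$ near $\overline{U'}$, and $\tilde\chi\in\mathcal G$ supported in $U$ and equal to $1$ near $z$.

For a large integer $J$, put $K=A_1J^{s-1}$ and $h=1/(eK)$. We fix $A_1$ so large that, for $F\in\{V,\tilde\chi,\nabla_x\tilde\chi\}$,
$$|\partial_t^iF|/i!\le C(K/2)^i,\qquad i\le J.\tag{3.4}$$
Let $\phi$ be the convolution of $J+1$ uniform probability densities on $[-\frac h{J+1},\frac h{J+1}]$, as in Ehrenpreis's cutoffs. For $|\sigma|\le J^s$ and $0\le j<J$, set
$$\phi_j(t)=(Kt)^j\phi(t)e^{i\sigma t},\qquad v_j=\phi_j*_tu.$$
Then $\|\phi_j\|_{L^1}\le e^{-j}$. Since $\|\phi^{(i)}\|_{L^1}\le(2J/h)^i$ for $i\le J$, integration by parts gives
$$|\hat\phi_j(\tau)|\le e^{-j}\Big(\frac{3J}{h|\tau-\sigma|}\Big)^J\le e^{-j-J}\qquad\text{for }|\tau|\ge C_1J^s.$$
On $U'$ we have $v_j=\phi_j*(\chi u)$. So (3.3) shows that $v=(v_j)_{j<J}$ satisfies
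$$\|v\|_{H^1(U')}\le\exp(CJ^{s^k})\mathcal O(u)+Ce^{-cJ}\|u\|_1.\tag{3.5}$$

Taylor's formula in time gives
$$\phi_j*(Fu)=\sum_{i<J-j}\frac{(-1)^i\partial_t^iF}{i!\,K^i}\,v_{j+i}+R_j,\qquad |R_j|\le C2^{j-J}e^{-J}\,\phi*|u|.\tag{3.6}$$
Take $F=V$. By (3.4), the coefficients of this system are $O(2^{-i})$. Therefore $|\Box v|\le C|v|+|G|$, with $C$ independent of $J$ and $\sigma$, and $\|G\|_{L^2}\le C(\mathcal O(u)+e^{-J}\|u\|_1)$. Lemma 2.1, with $\mu=e^{c'J}$ and $c'$ small, now gives (3.5) on $U$, with new constants.

Finally, the Fourier transform in time satisfies
$$\widehat{\tilde\chi u}(\sigma)=\int e^{-i\sigma t}\,\phi_0*(\tilde\chi u)\,dt .$$
Using (3.6) with $j=0$, for $\tilde\chi u$ and for its spatial gradient, we get
$$\|\widehat{\tilde\chi u}(\sigma)\|_{H^1(M)}\le C\|v\|_{H^1(U)}+Ce^{-J}\|u\|_1.$$
Integrating over $|\sigma|\le J^s$ costs only a power of $J$. Hence $\tilde\chi$ is $k$-good.

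*Proof of (Z2).* Extend $u$ to $\mathbb R\times M$ with comparable $H^1$ norm, and take $\vartheta,\tilde\vartheta$ from Theorem 2.2(b). Choose a $k$-good $\chi$ equal to $1$ near $\operatorname{supp}\vartheta$.

The Fourier transform of $\vartheta_\mu$ carries the factor $e^{-\tau^2/\mu}$. Moreover, $(1-\chi)\vartheta_\mu=O(e^{-c\mu})$ in $C^1$, and $m_\mu=O(e^{-c\mu})$ outside $[-2,2]$. Hence, by (3.3) with $J=3\mu$,
$$\|m_\mu(\tfrac{D_t}\mu)\vartheta_\mu u\|_{H^1}\le C\|\Pi_{3\mu}\chi u\|_{H^1}+Ce^{-c\mu}\|u\|_1\le\exp(C\mu^{s^k})\mathcal O(u)+Ce^{-c_1\mu}\|u\|_1 .$$
Apply Theorem 2.2(b) with $\kappa=c_1/2$. Since $m_\mu\ge1/2$ on $[-1/2,1/2]$ for large $\mu$,
$$\|\Pi_{\beta\mu/2}\tilde\vartheta_\mu u\|_{H^1}\le\exp(C\mu^{s^k})\mathcal O(u)+Ce^{-c\mu}\|u\|_1.$$

Near $(t_0,x_1)$ we have $\tilde\vartheta_\mu=1+O(e^{-c\mu})$ in $C^1$. Taking $\beta\mu=4J^s$ and using (3.2), we see that every $\tilde\chi\in\mathcal G$ supported there is $(k+1)$-good. Also, $\|(1-\Pi_{\beta\mu/2})\tilde\vartheta_\mu u\|_{L^2}\le C\mu^{-1}\|u\|_1$, which gives the cost $\exp(\kappa\mu^{s^k})$ near this point. ∎

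## 4. Semiglobal estimates

This section uses only (Z1) and (Z2). Let $S\subset M$ be compact and nonempty, and put $d=\operatorname{dist}(\cdot,S)$. Let $K\ge0$ and $0<R\le\infty$.

We say that $S$ satisfies **(B)** if, for each $x$ with $0<d(x)\le R$, there is a smooth function $\tilde d$ near $x$ such that
$$\tilde d\ge d,\qquad\tilde d(x)=d(x),\qquad|\nabla\tilde d|\equiv1,\qquad\operatorname{Hess}\tilde d(x)\le Kg,$$
and $\partial_\nu\tilde d(x)>0$ if $x\in\partial M$.

### 4.1. Almost characteristic hypersurfaces

**Lemma 4.1.** *Assume (B), and let $0\le\rho<b$ and $\rho\le R$. Suppose that $Z_k$ contains $[t_0-b,t_0+b]\times S$ and $\{t_0\}\times\{d\le\rho\}$. Then, for $0<\gamma<e^{-2Kb}$, it contains*
$$\big\{|t-t_0|\le b,\ \ d(x)\le\rho-|t-t_0|+\gamma(1-\rho/b)|t-t_0|\big\}.$$

*Proof.* By symmetry we may take $t_0=0$ and $t\ge0$. Write $\gamma=e^{-\beta b}$ with $\beta>2K$, and set
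$$r(t)=\rho-t+\gamma(1-\rho/b)\frac{e^{\beta t}-1}{\beta}.$$
On $[0,b]$ we have $-1<r'\le-\rho/b$, so $r\le\rho$ and $r(b)\le0$. Moreover,
$$r''=\beta(1+r')>K(1-r'^2).\tag{4.1}$$
Since $e^{\beta t}-1\ge\beta t$, it suffices to prove $\{0\le t\le b,\ d\le r(t)\}\subset Z_k$.

Suppose not. Maximize $r(t)-d(x)$ over the compact part of this set lying outside $Z_k$. Let the maximum be $\sigma\ge0$, attained at $z=(t_1,x_1)$. The hypotheses and $r(b)\le0$ imply $0<d(x_1)\le R$ and $0<t_1<b$.

Put $\psi=r(t)-\tilde d(x)-\sigma$. By maximality, $Z_k$ contains $\{\psi>0\}$ near $z$. The level set of $\psi$ is noncharacteristic because $|r'|<1$, and $\partial_\nu\psi(z)<0$ if $x_1\in\partial M$.

A null bicharacteristic projects to $t\mapsto(t,x(t))$, where $x(t)$ is a unit speed geodesic. It is tangent to $\{\psi=0\}$ at $z$ when $\langle\nabla\tilde d,\dot x\rangle=r'$. Since $|\nabla\tilde d|\equiv1$, the vector $\nabla\tilde d$ lies in the kernel of $\operatorname{Hess}\tilde d$. Thus, by (4.1),
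$$\frac{d^2}{dt^2}\psi(t,x(t))=r''-\operatorname{Hess}\tilde d(\dot x,\dot x)\ge r''-K(1-r'^2)>0.$$
So $\psi$ is admissible at $z$, and (Z1) gives $z\in Z_k$. This is a contradiction. ∎

### 4.2. Iteration

**Proposition 4.2.** *Assume (B). Let $(t_0-\ell,t_0+\ell)$ be a window, with $\ell\le b$ and $[t_0-b,t_0+b]\times S\subset Z_k$. Then, for $j\ge1$,*
$$\{t_0\}\times\{d\le\rho\}\subset Z^*_{k+j}\quad\text{whenever}\quad\rho\le R\ \text{ and }\ 1-\frac\rho b>\Big(1-e^{-2Kb}\frac\ell b\Big)^j.$$

*Proof.* Suppose that $\{t_0\}\times\{d\le\rho\}\subset Z_{k+j}$, with $0\le\rho<b$ and $\rho\le R$. This holds for $j=0$ and $\rho=0$. Put $\rho'=\rho+\gamma\ell(1-\rho/b)$.

By Lemma 4.1 and the hypothesis on $S$,
$$(t_0-\ell,t_0+\ell)\times\{d\le\max(\rho'-\ell,0)\}\subset Z_{k+j}.$$
Every point with $d<\rho'$ is at distance less than $\ell$ from $\{d\le\max(\rho'-\ell,0)\}$. So (Z2) gives $\{t_0\}\times\{d<\rho'\}\subset Z^*_{k+j+1}$.

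Since $1-\rho'/b=(1-\rho/b)(1-\gamma\ell/b)$, the claim follows by induction, letting $\gamma\uparrow e^{-2Kb}$. ∎

## 5. Applications

### 5.1. Two reductions

**From a time slice to the initial data.** It suffices to prove $\{t_0\}\times M\subset Z_N^*$ for some $t_0$. Indeed, (3.1) then holds, with the required cost, on $U=(t_0-\varepsilon,t_0+\varepsilon)\times M$ for some $\varepsilon>0$. It remains to use the two energy estimates
$$\|u\|_1\le C\big(\|(u_0,u_1)\|_{H^1\times L^2}+\|f\|_{L^2}\big),\qquad \|(u_0,u_1)\|_{L^2\times H^{-1}}\le C\big(\|u\|_{L^2(U)}+\|f\|_{L^2}\big).$$

The first is standard. For the second, assume for instance that $t_0\ge0$. By (1.2), the transpose $P^t$ has bounded coefficients. Let $P^ty=0$, with Dirichlet condition and data $(y_0,y_1)\in H^1_0\times L^2$. Let $\chi(t)$ equal $1$ for $t\le t_0$ and $0$ for $t\ge t_0+\varepsilon$. Then
$$\int_M\big((u_1+W_0(0)u_0)y_0-u_0y_1\big)=\int_0^T\!\!\int_M\big(u\,[P^t,\chi]y-f\chi y\big).$$
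Take first $y_0=0$, then $y_1=0$, and use the energy estimate for $y$.

**Boundary observation.** Choose $\beta\in C^\infty(\partial M)$ with $\beta\ge0$ and $\{\beta>0\}=\Gamma$. Push $\partial M$ outward in $\hat M$ by the distance $\epsilon\beta$. For small $\epsilon$ this gives a manifold $\tilde M$, whose boundary is strictly convex if $\partial M$ is. Every point of $\tilde M$ is within distance $\mathcal L$ of $\tilde\omega=\operatorname{int}\tilde M\setminus M$.

Extend $u$, $f$ and the lower order coefficients by zero. Then $u=0$ on $\tilde\omega$, and $Pu=f+\partial_\nu u\,\delta_\Gamma$. The trace theorem gives $\mathcal O(u)\le C(\operatorname{obs}(u)+\|f\|_{L^2})$. We apply (3.1) on $\tilde M$ and the energy estimates on $M$. So only internal observation needs to be treated.

### 5.2. Proof of Theorems 1.1, 1.3 and 1.5(a)

If $\ell>\mathcal L$, (Z0) and (Z2) give $\{t_0\}\times M\subset Z_1^*$ directly.

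In general, fix $b$ with $\mathcal L<b<T-|t_0|$. By compactness there is a finite union $S$ of closed balls $\overline B(x_i,r_0)\subset\omega\cap\operatorname{int}M$ such that $\max_Md<b$. We take $r_0$ smaller than the injectivity radius of $\hat M$.

We check (B) with $R=\infty$. Let $x\notin S$, and join it to a nearest center $x_i$ by a minimizing path. As $\partial M$ is empty or strictly convex, this path is a geodesic. It can meet $\partial M$ only at $x$, and then transversally. Let $y$ be its point at distance $r_0$ from $x$, and put
$$\tilde d=d(x)-r_0+\operatorname{dist}_{\hat M}(y,\cdot).$$
For $x'\in M$ near $x$, the short geodesic from $y$ to $x'$ stays in $M$. Hence $\tilde d\ge d$ near $x$, with equality at $x$. The Hessian of $\tilde d$ at $x$ is bounded by a constant depending only on $r_0$ and $\hat M$. Transversality gives the boundary condition.

Proposition 4.2, applied with $k=0$ and $\min(\ell,b)$ in place of $\ell$, now gives $\{t_0\}\times M\subset Z_N^*$ with $N\le C/\ell$. The sets of Section 3.1 yield Theorem 1.1, and those of Section 3.2 yield Theorem 1.3.

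On the torus, take $S=\{|x|\ge\mathcal L+\epsilon\}$. Then (B) holds with $K=0$ and $\tilde d=\mathcal L+\epsilon\mp x$. For $\epsilon$ small and $b$ close to $T$, the first inequality in (1.3) allows $j=N$ in Proposition 4.2. This proves Theorem 1.5(a). ∎

### 5.3. Proof of Theorem 1.2

Put $\sigma=(T-\mathcal L)/5$, and fix $\eta\in(0,1/4)$ with
$$\tfrac{1+\eta}{1-2\eta}(\mathcal L+\sigma)<\mathcal L+\tfrac32\sigma.$$
Below, $\ell$ is replaced by $\min(\ell,b)$ whenever Proposition 4.2 is used.

*Step 1: moving a ball.* Let $S=\overline B(y,b)$, where $3b$ is smaller than the injectivity radius of $\hat M$ and than $\operatorname{dist}(y,\partial M)$. Then (B) holds with $R=b$, $\tilde d=d$, and $K$ depending only on $b$. Assume that $[-\theta,\theta]\times S\subset Z_k$ and $\delta\le\eta b$.

For $|t|\le\theta-(1+\eta)b$, choose the midpoint $t_0$ of a window with $|t-t_0|\le\eta b$. Proposition 4.2 gives $\{t_0\}\times\{d\le(1-\eta)b\}\subset Z_{k+j}$ for some $j\le C_b/\ell$, independent of $t$. Lemma 4.1 then gives $\{t\}\times\{d\le(1-2\eta)b\}\subset Z_{k+j}$. So we may move the center of the ball by $(1-2\eta)b$, at the price of reducing $\theta$ by $(1+\eta)b$.

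*Step 2: the interior.* Join $x\in\operatorname{int}M$ to $\omega$ by a path in $\operatorname{int}M$ of length less than $\mathcal L+\sigma$. Choose $b<\sigma/4$ so small that Step 1 applies along the path and the first ball lies in $\omega$. Start with $\theta=T-\sigma$ and move the ball to $x$. The total reduction of $\theta$ is at most $\mathcal L+2\sigma$.

We obtain $[-2\sigma,2\sigma]\times\overline B(x,b)\subset Z_k$ with $k\le C_x/\ell$. By compactness, for each compact $S_1\subset\operatorname{int}M$ there are $\delta\le\sigma$ and $C$ such that $[-2\sigma,2\sigma]\times S_1\subset Z_k$ with $k\le C/\ell$. If $\partial M=\emptyset$, we conclude using $Z_k\subset Z^*_{k+1}$.

*Step 3: the boundary.* Take $S_1=\{\operatorname{dist}(\cdot,\partial M)\ge r_0\}$, with $r_0<\sigma$ small. Outside $S_1$, the function $d=r_0-\operatorname{dist}(\cdot,\partial M)$ is smooth, and $\partial_\nu d=1$ on $\partial M$. So (B) holds. Apply Proposition 4.2 with $b=\sigma$ to a window whose midpoint satisfies $|t_0|\le\sigma$. This gives $\{t_0\}\times M\subset Z_N^*$ with $N\le C/\ell$. ∎

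### 5.4. Proof of Corollary 1.4

Compare $u$ with the free wave having the same data. Duhamel's formula and the energy estimate in $L^2\times H^{-1}$ give
$$\|(u_0,u_1)\|_{H^1\times L^2}\le C\|u\|_{H^1((-T,T)\times\omega)}+C\|(u_0,u_1)\|_{L^2\times H^{-1}}.$$
Apply (1.1) with a fixed large $\mu$, and absorb its last term. ∎

### 5.5. Proof of Theorem 1.6

Let $p$ now be the principal symbol of this operator. Suppose that $u=0$ on $\{\phi>0\}$, where $\phi(0)=0$ and $p(0,d\phi(0))\ne0$, but that $0\in\operatorname{supp}u$. We work in a small closed ball of radius $r$ centered at $0$.

Divide $[-r,r]$ into intervals of length at most $\epsilon$. In each of them choose a nonnegative $\beta_j\in C_c^\infty(\mathcal A)$ whose integral is the length of the interval. Define $\chi(t)$ by
$$\chi''=K\Big(1-\sum_j\beta_j\Big),\qquad\chi(-r)=\chi'(-r)=0.$$
Then $\|\chi\|_{C^1}\le CK\epsilon$, and $\chi''=K$ outside $\mathcal A$.

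Set $\psi(z)=\phi(z)-|z|^2+\chi(t)$, choosing first $K$ large and then $\epsilon$ small. The level sets of $\psi$ are noncharacteristic. Since $\phi\le0$ on $\operatorname{supp}u$, the maximum of $\psi$ over the part of $\operatorname{supp}u$ in the ball is attained at an interior point $z_1=(t_1,x_1)$. Near $z_1$, $u$ vanishes on $\{\psi>\psi(z_1)\}$.

If $t_1\in\mathcal A$, the uniqueness theorem across noncharacteristic hypersurfaces for operators analytic in time [RZ, H97, T99] gives $z_1\notin\operatorname{supp}u$.

If $t_1\notin\mathcal A$, note that $(H_pt)^2\ge c|\zeta|^2$ on $\{p=0\}$. Therefore $H_p^2\psi\ge(cK-C)|\zeta|^2>0$ there, and Hörmander's theorem [H85, §28.3] gives the same contradiction. ∎

## 6. Lower bounds on the torus

We prove Theorem 1.5(b) and (c) together. For a function on any region of space-time, set
$$\|F\|=\sum_{|\alpha|\le m}\frac{\sup|\partial^\alpha F|}{\alpha!}\quad\text{in case (b)},\qquad \|F\|=\sum_\alpha\frac{\sup|\partial^\alpha F|}{\alpha!^s}\quad\text{in case (c)}.$$
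Both norms are submultiplicative. If $\Phi$ is real and linear, with coefficients bounded by $\lambda$, then $\|e^{\pm i\Phi}\|\le\Xi(\lambda)$. Here $\Xi(\lambda)=(1+3\lambda)^m$ in case (b), and $\Xi(\lambda)=e^{3s\lambda^{1/s}}$ in case (c).

In case (b), put $s=2$. Fix $\theta\in(1/s,1)$, and then $r>1$ with $\theta<1/(2r-1)$. We write $G^r$ for the Gevrey class of order $r$.

### 6.1. Geometric setting

Put $q=1-\ell/T$. By (1.3), we can choose $T<T_1<T^*$ with $q^{N-1}>1-\mathcal L/T^*$. For $1\le k\le N$, set
$$v_k=1-(1-\mathcal L/T^*)q^{1-k}\in(0,1),\qquad X_k(t)=\mathcal L-v_k(T^*-|t|).$$
Then $X_1(0)=0$, and $X_1<\dots<X_N<\mathcal L$ on $[-T_1,T_1]$. Moreover,
$$X_{k+1}(\ell)-X_k(0)-\ell=(1-v_k)\Big(\frac{T^*-\ell}q-T^*\Big)>0.\tag{6.1}$$
Choose $\eta>0$ so that $5\eta$ is smaller than all the quantities (6.1), $v_k\ell$, $X_{k+1}-X_k$ and $\mathcal L-X_N$ on $[-T_1,T_1]$.

Let $\mathcal X$ be the closure, for $\|\cdot\|$, of the functions of finite norm with compact support in $\{|t|>\ell,\ |x|>2\eta\}$. By mollification, the compactly supported $G^r$ functions are dense in $\mathcal X$. Fix such a function $V_0$, and put $P_0=\Box+V_0$. All the constructions below take place on $|t|\le T_1$.

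### 6.2. Beams

Fix $a\in G^r$, supported in $[-2\eta,2\eta]$ and equal to $1$ on $[-\eta,\eta]$.

**Lemma 6.1.** *Let $|v|<1$, and assume that the strip $\Sigma=\{|x-x_0-vt|\le2\eta\}$ lies in $\{|x|<\mathcal L\}$. For large $\lambda$ with $\lambda\sqrt{1-v^2}\in\mathbb N$, put $\Phi=\lambda(vx+\sqrt{1-v^2}\,y-t)$. There is a solution $e^{i\Phi}A+w$ of $P_0u=0$ such that:*

- *$A$ is supported in $\Sigma$, $A|_{t=0}=a(x-x_0)$, and $\|A-a(x-x_0-vt)\|\to0$ as $\lambda\to\infty$;*
- *$w$ has zero Cauchy data at $t=0$, and vanishes where $\operatorname{dist}(x,x_0)>2\eta+|t|$;*
- *$\|w\|+\|\nabla_{t,x,y}w\|\le e^{-\lambda^\theta}$.*

*In case (b), for $x_0=v=0$, one can replace $e^{-\lambda^\theta}$ by $e^{-c_1\lambda}$, by letting $a$ depend on $\lambda$ and dropping the claim on $\|A-a\|$. The Cauchy data then have norm at most $C_1\lambda$ in $H^1\times L^2$. The constants $c_1,C_1$ do not depend on $V_0$.*

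*Proof.* Use the coordinates $(t,\ x-x_0-vt,\ y-\sqrt{1-v^2}\,t)$. In these coordinates, $P_0(e^{i\Phi}A)=e^{i\Phi}(P_0A-2i\lambda\partial_tA)$. Define
$$A_0=a,\qquad A_{j+1}=\frac1{2i}\int_0^tP_0A_j,\qquad A=\sum_{j\le J}\lambda^{-j}A_j.$$
Each $A_j$ is supported in $\Sigma$, and $P_0(e^{i\Phi}A)=e^{i\Phi}\lambda^{-J}P_0A_J$. Let $w$ be the solution with zero Cauchy data that cancels this error. Its support property follows from finite speed of propagation.

For $1\le\gamma\le\Lambda$, consider the seminorms
$$[F]_n=\max_{|\alpha|\le n}\Lambda^{-|\alpha|}\sup_\Sigma e^{-\gamma|t|}|\partial^\alpha F|.$$
Integration from $0$ to $t$ has norm at most $1/\gamma$, and $[\Box F]_{n-2}\le C\Lambda^2[F]_n$. Suppose that $\Lambda\ge C_0n^r$, with $C_0$ large. Then $[a]_n\le C$, and by Leibniz's formula multiplication by $V_0$ has norm at most $C$. Thus
$$|\partial^\alpha A_j|\le Ce^{\gamma|t|}(C\Lambda^2/\gamma)^j\Lambda^{|\alpha|},\qquad 2j+|\alpha|\le n.\tag{6.2}$$
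For $j\ge1$, take $n=2j+|\alpha|$, $\Lambda=C_0n^r$ and $\gamma=j$. We get
$$|\partial^\alpha A_j|\le C^{j+|\alpha|+1}j^{(2r-1)j}\alpha!^r.$$

Choose $J=\lfloor\lambda^{\theta'}\rfloor$ with $\theta<\theta'<1/(2r-1)$. Then $J^{2r-1}/\lambda\to0$. Since $r<s$, this gives $\|A-a\|\to0$. Also, $\lambda^{-J}P_0A_J$ is $O(e^{-J})$ in a fixed $G^r$ norm. For $1/\theta'<s'<s$, the error is therefore $O(e^{-J/2})$ in a fixed $G^{s'}$ norm.

The Cauchy problem for $P_0$ is well posed in $G^{s'}$. This is the energy estimate with the Fourier weight $e^{c\langle D_{x,y}\rangle^{1/s'}}$, time derivatives being given by the equation. The bound on $w$ follows.

For the last assertion, let $J=\lfloor\epsilon\lambda\rfloor$ and $n=2J+m+6$. Take for $a$ an Ehrenpreis cutoff, with the same support and plateau, and with $|a^{(k)}|\le\Lambda^k$ for $k\le n$, where $\Lambda=C_\eta n$. Since $V_0=0$ on $\Sigma$, (6.2) holds with constants independent of $V_0$. Take $\gamma=\Lambda$. The error is bounded in $C^{m+4}$ by
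$$C\lambda^{m+6}e^{\Lambda T_1}(C\Lambda/\lambda)^J\le e^{-J},$$
for $\epsilon$ small and $\lambda$ large. Energy estimates then bound $w$, and (6.2) at $t=0$ bounds the Cauchy data. ∎

### 6.3. Construction of the potential

Let $\lambda_1\to\infty$ through the integers. Put $\delta_0=1$ and $\delta_k=e^{-\lambda_k^\theta}$, except that $\delta_1=e^{-c_1\lambda_1}$ in case (b). Let $\lambda_{k+1}$ be the largest number such that
$$\lambda_{k+1}\sqrt{1-v_{k+1}^2}\in\mathbb N,\qquad\Xi(\lambda_{k+1})\le\delta_k^{-1/4}.$$
Then $\delta_{k+1}$ is eventually smaller than any fixed power of $\delta_k$. More precisely, for large $\lambda_1$,
$$\delta_N^{-1}\ge E_N(c_2\lambda_1)\ \text{ in case (b)},\qquad \log\delta_N^{-1}\ge c_2\lambda_1^{\theta(\theta s)^{N-1}}\ \text{ in case (c)},\tag{6.3}$$
with $c_2$ independent of $V_0$. Indeed, in case (b) we have $\log\delta_{k+1}^{-1}\ge\delta_k^{-\theta/(5m)}$. In case (c), $\lambda_{k+1}$ is comparable to $\lambda_k^{\theta s}$.

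Let $b_1+w_1$ be the beam of frequency $\lambda_1$ along $x=0$. For $k\ge2$, let $b_k+w_k$ be the sum of the four beams of frequency $\lambda_k$ along the lines $x=\pm X_k(0)\pm v_kt$. Here $b_k$ is the sum of the terms $e^{i\Phi}A$, and it is supported in $\{|x|\le X_k+2\eta\}$.

Take $\chi\in G^r$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\chi_k=\chi\Big(\frac{|x|-X_{k+1}(t)}\eta\Big)\quad(k<N),\qquad\chi_N=1,$$
$$U_k=b_k+\chi_kw_k,\qquad u=\sum_{k=1}^N\delta_{k-1}^{1/2}U_k.$$
By (6.1) and the choice of $\eta$, we have $\chi_k=1$ near the support of $w_k$ when $|t|\le\ell+\eta$. Also $\chi_k=1$ near the support of $b_k$. Hence $P_0U_N=0$. For $k<N$, the function $g_k=P_0U_k=[P_0,\chi_k]w_k$ satisfies $\|g_k\|\le C\delta_k$, and it is supported in
$$Y_k=\{X_{k+1}\le|x|\le X_{k+1}+\eta,\ \ |t|\ge\ell+\eta\}.$$
These sets are pairwise disjoint. On each component of $Y_k$:

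- $U_j=0$ for $j<k$, and $\|U_k\|\le C\delta_k$;
- exactly one of the four strips of $b_{k+1}$ is present, and its profile $a$ equals $1$ there;
- for $j\ge k+2$, $\|\delta_{j-1}^{1/2}U_j\|\le C\delta_{j-1}^{1/4}\le C\delta_{k+1}^{1/4}$.

On this component we can therefore write $u=\delta_k^{1/2}e^{i\Phi}(1+\mathcal E)$, with
$$\|\mathcal E\|\le o(1)+C\delta_k^{-3/4}\big(\delta_k+\delta_{k+1}^{1/4}\big)\to0.$$
So $u$ does not vanish on $Y_k$, and a Neumann series gives $\|1/u\|\le2\delta_k^{-3/4}$ on each component. Define
$$V=V_0-\zeta(t)\sum_{k<N}\delta_{k-1}^{1/2}\,g_k/u,$$
where $\zeta\in G^r$ is supported in $(-T_1,T_1)$ and equals $1$ on $[-T,T]$. Then $V\in\mathcal X$, $\|V-V_0\|\le C\delta_1^{1/4}\to0$, and $(\Box+V)u=0$ in $Q$.

On $\omega$ only $w_N$ contributes, so $\operatorname{obs}(u)\le C\delta_N$. The terms with $k\ge2$ have Cauchy data tending to zero in $H^1\times L^2$. Hence
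$$\|u_0\|_{L^2}\ge c_0,\qquad\|(u_0,u_1)\|_{H^1\times L^2}\le C_2\lambda_1,$$
with $c_0,C_2$ independent of $V_0$. For $\mu=2C_2\lambda_1/c_0$, estimate (1.1) would force
$$F(\mu)\ge c_0/(2C\delta_N).\tag{6.4}$$

### 6.4. End of the proof

In case (b), put $F_n(\mu)=E_N(c\mu)$, with $c>0$ small and independent of $V_0$. In case (c), put $F_n(\mu)=\exp(\mu^{s^{N-1}-1/n})$.

Let $\mathcal X_n$ be the set of $V\in\mathcal X$ for which (1.1), with $F=F_n$ and $f=0$, fails for some data and some $\mu\ge n$. This set is open, since for fixed data the solution depends continuously on $V$. It is dense by (6.3) and (6.4), where in case (c) we take $\theta$ close enough to $1$.

By Baire's theorem, $\bigcap_n\mathcal X_n$ is nonempty. Any of its elements has the properties stated in Theorem 1.5(b) or (c). ∎

## References

[AB] S. Alinhac, M. S. Baouendi, *A non uniqueness result for operators of principal type*, Math. Z. 220 (1995).

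[AFO] S. Alexakis, A. Feizmohammadi, L. Oksanen, *Lorentzian Calderón problem under curvature bounds*, arXiv:2008.07508.

[BKL] R. Bosi, Y. Kurylev, M. Lassas, *Stability of the unique continuation for the wave operator via Tataru inequality and applications*, arXiv:1506.04318.

[BLR] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).

[FO] S. Filippas, L. Oksanen, *On the blowup of quantitative unique continuation estimates for waves and applications to stability estimates*, arXiv:2502.13040.

[GS] S. Guisset, A. Shao, *On counterexamples to unique continuation for critically singular wave equations*, arXiv:2308.03525.

[H85] L. Hörmander, *The Analysis of Linear Partial Differential Operators IV*, Springer, 1985.

[H97] L. Hörmander, *On the uniqueness of the Cauchy problem under partial analyticity assumptions*, in Geometrical Optics and Related Topics, Birkhäuser, 1997.

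[H00] L. Hörmander, *A counterexample of Gevrey class to the uniqueness of the Cauchy problem*, Math. Res. Lett. 7 (2000).

[IK] A. D. Ionescu, S. Klainerman, *Uniqueness results for ill posed characteristic problems in curved space-times*, arXiv:0711.0042.

[Leb] G. Lebeau, *Contrôle analytique I : estimations a priori*, Duke Math. J. 68 (1992).

[Ler] N. Lerner, *Unique continuation through transversal characteristic hypersurfaces*, arXiv:1601.07814.

[LL] C. Laurent, M. Léautaud, *Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves*, J. Eur. Math. Soc. 21 (2019). Numbering refers to arXiv:1506.04254, June 2015.

[LL22] C. Laurent, M. Léautaud, *Tunneling estimates and approximate controllability for hypoelliptic equations*, Mem. Amer. Math. Soc. 276 (2022).

[LLZ] Z. Liao, Q. Lü, X. Zhang, *Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk*, arXiv:2610.25327.

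[R91] L. Robbiano, *Théorème d'unicité adapté au contrôle des solutions des problèmes hyperboliques*, Comm. Partial Differential Equations 16 (1991).

[R95] L. Robbiano, *Fonction de coût et contrôle des solutions des équations hyperboliques*, Asymptotic Anal. 10 (1995).

[RZ] L. Robbiano, C. Zuily, *Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients*, Invent. Math. 131 (1998).

[T95] D. Tataru, *Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem*, Comm. Partial Differential Equations 20 (1995).

[T99] D. Tataru, *Unique continuation for operators with partially analytic coefficients*, J. Math. Pures Appl. 78 (1999).
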